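\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{quest}[conj]{Question}
\newcommand{\olx}{\overline{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}

\title{Exact solution of general prudent walks\\ and the growth of prudent polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A walk on the square lattice is prudent if it never steps towards a vertex it has already visited. Several subclasses of prudent walks and polygons have been solved, but the enumeration of the unrestricted models has remained open. Here we treat the corners of the bounding box as interacting boundaries and apply the kernel method. We obtain the generating function of all prudent walks as an explicit sum of algebraic functions, and prove that it has infinitely many poles and so is not D-finite. We also show that the number of prudent polygons of perimeter $2n$ is $\mu^n\exp(-\kappa n^{1/3}+O(\log n))$, with exact values for $\mu\approx4.41718$ and $\kappa\approx0.929$. The polygons therefore do not follow the power law suggested by series analysis, and their generating function is not D-finite either.
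\end{abstract}

\section{Introduction}

Self-avoiding walks have resisted exact enumeration, and much effort has gone into finding large subclasses that can be counted. Prudent walks are one of the most natural, since they have no preferred direction and keep all the symmetries of the lattice \cite{turban,duchi,dethridge,bm,garoni}.

The known exact solutions on the square lattice give up this symmetry, by confining the endpoint of the walk to two or three sides of its bounding box. Duchi \cite{duchi} showed that two-sided walks have an algebraic generating function. Bousquet-M\'elou \cite{bm} solved three-sided walks and proved that their generating function is not D-finite. For general prudent walks she gave a functional equation in three catalytic variables, and left its solution and the nature of the series open. P\'etr\'elis, Sun and Torri \cite{pst} later found the scaling limit of these walks and confirmed that they share the growth constant of the two-sided ones.

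Less is known about prudent polygons. Schwerdtfeger \cite{schwerdtfeger} solved the two- and three-sided cases, whose growth constants differ. For general polygons Garoni, Guttmann, Jensen and Dethridge \cite{garoni} fitted series data to a power law and estimated the growth constant to be about $4.415$. To our knowledge neither its exact value nor the nature of the generating function has been determined.

We approach both problems through the kernel method, in a form that resembles the treatment of interacting boundaries by Beaton, Owczarek and Rechnitzer \cite{bor}. In their quarter plane models, a boundary weight changes only the coefficients of the boundary terms, so the kernel symmetry $x\mapsto\olx\equiv x^{-1}$ remains available. Using it produces an extra unknown. They remove this by a second application of the same equation, and the solution acquires a new denominator. Prudent walks carry no boundary weights, but we will see that the corners of the box behave as if they did, and that two analogous steps apply. Our results come from the zeros of the resulting denominators.

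\subsection{The model}
A walk on $\mathbb Z^2$ with steps N, S, E, W, starting at the origin, is \emph{prudent} if no step points towards a previously visited vertex, at any distance. Let $g_n$ be the number of prudent walks of length $n$. For $n\geq2$, a \emph{prudent polygon} of perimeter $2n$ is a prudent walk of length $2n-1$ that ends at a neighbour of the origin. Let $p_n$ be the number of these. The generating functions are
\begin{equation}
G(t)=\sum_{n\geq0}g_nt^n,\qquad P(z)=\sum_{n\geq2}p_nz^n .
\end{equation}
A series is \emph{D-finite} if it satisfies a non-trivial linear differential equation with polynomial coefficients. Such a series has only finitely many singularities.

\subsection{Main results}
Table~\ref{tab} places our two results among the earlier ones.

\begin{table}[h!]
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Class & Walks & Polygons\\ \hline
two-sided & algebraic \cite{duchi} & algebraic \cite{schwerdtfeger}\\
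three-sided & not D-finite \cite{bm} & not D-finite \cite{schwerdtfeger}\\
general & not D-finite (Theorem~\ref{thm walks}) & not D-finite (Theorem~\ref{thm polygons})\\ \hline
\end{tabular}
\caption{The nature of the generating functions of prudent walks and polygons.}
\label{tab}
\end{center}
\end{table}

\begin{thm}\label{thm walks}
The series $G(t)$ is given explicitly by~\eqref{eqn solution}. It extends to a meromorphic function in the disc $|t|<\sqrt2-1$, with infinitely many poles accumulating at $\sqrt2-1$. In particular it is not D-finite.
\end{thm}
\begin{proof} See Section~\ref{sec walks}. \end{proof}

\begin{thm}\label{thm polygons}
As $n\to\infty$,
\begin{equation}\label{eqn main}
p_n=\mu^n\exp\left(-\kappa n^{1/3}+O(\log n)\right).
\end{equation}
Here $\mu=\tau^{-2}\approx4.41718$, where $\tau\approx0.475803$ is a root of
\begin{equation}\label{eqn poly}
2-7t+2t^2+10t^3+8t^4-18t^5-16t^6+6t^8+t^9-2t^{10}-2t^{11},
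\end{equation}
and $\kappa\approx0.929$ is given by~\eqref{eqn constants}. The series $P(z)$ is not D-finite.
\end{thm}
\begin{proof} See Section~\ref{sec polygons}. \end{proof}

Section~\ref{sec fe} sets up and solves the functional equation common to both models. Walks are treated in Section~\ref{sec walks} and polygons in Section~\ref{sec polygons}, and these two sections can be read independently. Section~\ref{sec discussion} collects some open questions. Throughout, $c$ and $C$ are positive constants that may change from line to line, and $f\asymp g$ means $cg\leq f\leq Cg$.

\section{The general functional equation}\label{sec fe}

\subsection{Phases}
The \emph{box} of a walk is the smallest rectangle containing it, and a step is \emph{inflating} if it enlarges the box. Suppose that a prudent walk has just taken an inflating step, to the north say. Its endpoint is then the only visited vertex in the top row, and every column of the box has a visited vertex below that row. So the walk may run east or west along the top side, but it cannot reverse or step south. At any point it may step north, and at a corner it may step outwards and inflate the adjacent side.

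A prudent walk is therefore a sequence of inflating steps, each followed by a straight (possibly empty) run along the new side. A \emph{phase} is a maximal group of consecutive inflating steps in the same direction, together with their runs. Decompositions of this kind are used in \cite{bfv,pst}. The \emph{span} of a phase is the length of the side being pushed outwards. It equals the number of earlier inflating steps perpendicular to the phase, so the $k$th phase has span at least $\lfloor k/2\rfloor$.

Each phase starts at one end of its side. Every phase but the last is \emph{complete}, meaning that it finishes at an end of its side, where the next phase begins. A complete phase \emph{returns} if this is the end at which it started, and \emph{crosses} otherwise. The first phase has span $0$, and we regard the two directions in which the walk may then turn as the two ends.

\subsection{A phase as a walk with interacting boundaries}
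Fix the span $L$. Give each step weight $t$, and each inflating step a further weight $w$. Let $\phi_i$ be the generating function of phases that finish at distance $i$ from the starting end. Then $R_L(w)=\phi_0$ counts returning phases and $X_L(w)=\phi_L$ counts crossing phases. Put $S_L=R_L+X_L$. Runs are counted by the matrix $M_L=(t^{|i-j|})_{0\leq i,j\leq L}$, so
\begin{equation}\label{eqn matrix}
\phi_i=\sum_{k\geq1}(tw)^k(M_L^k)_{i0},\qquad\text{and hence}\qquad (M_L^{-1}-tw)\phi=tw\,e_0 ,
\end{equation}
where $e_0=(1,0,\dots,0)^T$. Direct multiplication shows that for any vector $f$,
\begin{equation}\label{eqn inverse}
(1-t^2)(M_L^{-1}f)_i=(1+t^2)f_i-tf_{i-1}-tf_{i+1},\quad\text{where } f_{-1}=tf_0,\ f_{L+1}=tf_L .
\end{equation}
Thus $\Phi(x)=\sum_i\phi_ix^i$ satisfies
\begin{equation}\label{eqn fe}
\left(t+t^{-1}-(1-t^2)w-x-\olx\right)\Phi(x)=(1-t^2)w-(\olx-t)R_L-(x-t)x^LX_L .
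\end{equation}
The long runs have disappeared. Equation~\eqref{eqn fe} has the kernel of a nearest-neighbour walk, and the coefficients $\olx-t$ and $x-t$ are those of two attractive walls (compare \cite{bor,slit}).

Let $Y\equiv Y(w)=t+t^2w+\cdots$ be the root of the kernel that is a power series in $t$. With $\omega\equiv\omega(t)=\frac{1-t}{t(1+t)}$, its equation can be written in either of the forms
\begin{equation}\label{eqn root}
Y+Y^{-1}=2+(1-t^2)(\omega-w),\qquad w=\frac{(1-tY)(Y-t)}{t(1-t^2)Y}.
\end{equation}
Define
\begin{equation}\label{eqn AB}
A(w)=\frac{Y-t}{t},\qquad B(w)=\frac{Y-t}{Y^{-1}-t},\qquad\text{so that}\qquad 1-B=\frac{1-Y^2}{1-tY}.
\end{equation}
Notice that $B$ is the ratio of the two boundary coefficients.

\begin{lem}\label{lem phase}
For all $L\geq0$,
\begin{equation}\label{eqn RXS}
R_L=A\,\frac{1-BY^{2L}}{1-B^2Y^{2L}},\qquad X_L=\frac{A(1-B)Y^L}{1-B^2Y^{2L}},\qquad S_L=A\,\frac{1+Y^L}{1+BY^L}.
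\end{equation}
\end{lem}
\begin{proof}
Since $\Phi$ is a polynomial in $x$, we may cancel the kernel with both $x=Y$ and $x=Y^{-1}$. After dividing by $Y^{-1}-t$, this gives $A=R_L+BY^LX_L$ and $A=BR_L+Y^{-L}X_L$. Solving the pair gives~\eqref{eqn RXS}.
\end{proof}

\begin{lem}\label{lem bounds}
The series $A,Y,B$ in $t$ and $w$ have non-negative coefficients, and $A$ is divisible by $tw$. For $0<t\leq\frac12$ and $0<w<\omega$ they converge, with $Y<1$ and $B<1$, and $Y\to1$ as $w\to\omega$. In this range
\begin{gather}
R_L\leq A,\qquad R_L\geq A\,(1-2/L)\quad(L\geq1),\qquad X_L\leq AY^L,\label{eqn Rbounds}\\
A\leq S_L\leq A\left(1+(1-B)Y^L\right),\qquad \sum_{L\geq0}(1-B)Y^L\leq4.\label{eqn Sbounds}
\end{gather}
\end{lem}
\begin{proof}
By~\eqref{eqn RXS}, $A$ is the coefficientwise limit of $R_L$. Also $Y=t(1+A)$ and $B=tAY/(1-tY)$, which gives the first claim. The row sums of $M_L$ are at most $\frac{1+t}{1-t}$, so $A$ converges for $w<\omega$. By continuity in $w$, $Y$ is then the root of~\eqref{eqn root} in $(0,1)$. The inequalities follow from~\eqref{eqn AB} and~\eqref{eqn RXS}. For the lower bound on $R_L$ we use
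\[
1-\frac{R_L}{A}=\frac{B(1-B)Y^{2L}}{1-B^2Y^{2L}}\leq\frac{2(1-Y^2)Y^{2L}}{1-Y^{2L}}\leq\frac2L.\qedhere
\]
\end{proof}

\section{Prudent walks}\label{sec walks}

\subsection{The solution}
Let $F(u,w)$ count non-empty sequences of complete phases whose first step is north. Here $u$ marks the span of the last phase and $w$ marks the other dimension of the box. The two dimensions exchange roles at each phase, so
\begin{equation}\label{eqn Fcoeff}
[u^L]F(u,w)=S_L(w)\,[u^L]\left\{1+F(w,u)\right\}.
\end{equation}
The last phase of a walk may finish anywhere, and is counted by $\Phi(1)$. Setting $x=w=1$ in~\eqref{eqn fe} gives $\Phi(1)=t(1+t-S_L(1))/(1-2t-t^2)$. Summing over $L$ and the four initial directions, we find
\begin{equation}\label{eqn G}
G(t)=1+\frac{4t\left(1+t+tF(1,1)\right)}{1-2t-t^2}.
\end{equation}

Multiply~\eqref{eqn Fcoeff} by $u^L(1+BY^L)$ and sum over $L$. Writing $u'=uY(w)$, we have
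\begin{equation}\label{eqn F}
F(u,w)-A(w)F(w,u)=2A(w)+A(w)F(w,u')-B(w)F(u',w).
\end{equation}
This can also be obtained by cancelling the kernel in the equation of \cite{bm}. The left-hand side, which we call $E(u,w)$, contains the extra unknown $F(w,u)$. We eliminate it by using the same equation with $u$ and $w$ exchanged:
\begin{equation}\label{eqn FE}
F(u,w)=\frac{E(u,w)+A(w)E(w,u)}{1-A(u)A(w)}.
\end{equation}
Now substitute~\eqref{eqn FE} into the right-hand side of~\eqref{eqn F}. For $v=(u,w)$ put $\alpha(v)=A(u')A(w)$. Then
\begin{equation}\label{eqn E}
E(u,w)=2A(w)+\frac{\alpha(v)-B(w)}{1-\alpha(v)}\,E(u',w)+\frac{A(w)(1-B(w))}{1-\alpha(v)}\,E(w,u').
\end{equation}

Consider the binary tree with root $(1,1)$ in which the node $v=(u,w)$ has two children: the \emph{stay} child $(u',w)$ and the \emph{switch} child $(w,u')$. Label the two edges by the corresponding coefficients in~\eqref{eqn E}, and let $\Pi(v)$ be the product of the labels from the root to $v$. Every label is $O(t)$, so~\eqref{eqn E} may be iterated in the ring of formal power series. Since $E(1,1)=(1-A(1))F(1,1)$, we arrive at
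\begin{equation}\label{eqn solution}
G(t)=1+\frac{4t}{1-2t-t^2}\Bigg(1+t+\frac{2t}{1-A(1)}\sum_{v=(u,w)}\Pi(v)A(w)\Bigg),
\end{equation}
where the sum is over all nodes of the tree. The expansion begins
\[
G(t)=1+4t+12t^2+36t^3+100t^4+276t^5+748t^6+O(t^7).
\]

\subsection{Analytic continuation}
Iterated kernel solutions often have infinitely many poles \cite{bm,mishna}. The difficulty here is that many nodes of the tree might produce the same pole, and their contributions could cancel. We begin with a formula for the residues.

Let $t_*=\sqrt2-1$, so that $\omega(t_*)=1$. For $0<t<t_*$ we have $Y(1)<1$ and $A(1)<\sqrt2$, and these tend to $1$ and $\sqrt2$ as $t\to t_*$.

\begin{lem}\label{lem F}
If $0<t<t_*$, $0<u,w\leq1$ and $\alpha=A(u)A(w)<1$, then
\[
A(w)+\alpha\leq(1-\alpha)F(u,w)\leq e^8\left(A(w)+\alpha\right).
\]
\end{lem}
\begin{proof}
In a sequence counted by $F(u,w)$, the inflating steps of the phases have weights $w,u,w,\dots$, reading backwards from the last phase. Whatever precedes it, the $k$th phase has total weight between $A$ and $A(1+(1-B)Y^{\lfloor k/2\rfloor})$, evaluated at $u$ or $w$ as appropriate. By~\eqref{eqn Sbounds}, the correction factors of each parity have product at most $e^4$. Summing the products of the $A$'s over the number of phases gives $(A(w)+\alpha)/(1-\alpha)$.
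\end{proof}

The coordinates of each node are power series in $t$ with non-negative coefficients, bounded by $1$ in $|t|<t_*$. So $\alpha(v)$ is analytic in this disc, and its derivative $\dot\alpha(v)$ with respect to $t$ is positive on $(0,t_*)$. For $t$ in this interval, $\alpha$ decreases strictly from parent to child. Moreover
\begin{equation}\label{eqn alpha}
\alpha(v)\leq A(1)^2u'w\leq2u'w,
\end{equation}
and $u'w\leq Y(1)^{d+1}$ at depth $d$.

Fix $t_0\in(0,t_*)$. Only finitely many nodes have $\alpha\geq1$ at $t_0$, and we apply~\eqref{eqn E} at exactly those nodes. This expresses $E(1,1)$ through finitely many $E(v)$ with $\alpha(v)<1$. By~\eqref{eqn F} and Lemma~\ref{lem F}, each of these is analytic in a disc of radius greater than $t_0$. As $t_0$ is arbitrary, $E(1,1)$ and $G$ are meromorphic in $|t|<t_*$.

Call $v$ \emph{critical} if $\alpha(v)=1$ at $t_0$. The ancestors of a critical node have $\alpha>1$ and its children have $\alpha<1$. So $\Pi(v)$ is analytic at $t_0$, and~\eqref{eqn E} gives
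\begin{equation}\label{eqn residue}
\operatorname*{Res}_{t=t_0}E(1,1)=-\sum_{v\text{ critical}}\frac{\Pi(v)\,(1-B(w))\,N(v)}{\dot\alpha(v)},
\end{equation}
where $N(v)=E(u',w)+A(w)E(w,u')$. By~\eqref{eqn FE}, $N(v)$ is the limit of $(1-\alpha(v))F(u',w)$ as $t$ increases to $t_0$. Lemma~\ref{lem F} then shows that $1\leq N(v)\leq3e^8$.

\subsection{The dominant node}
Let $v_k$ be the node reached from the root by $k-1$ stay edges. Then $\alpha(v_k)=A(1)A(Y(1)^k)$ increases from $0$ to $2$ on $(0,t_*)$, so it equals $1$ at a unique point $t_k$. These points increase strictly, and $t_k\to t_*$ by~\eqref{eqn alpha}. We will show that, for large $k$, the term of $v_k$ in~\eqref{eqn residue} at $t_0=t_k$ outweighs all the others together.

From now on everything is evaluated at $t=t_k$ with $k$ large, and constants do not depend on $k$. Write $\eps=-\log Y(1)$ and $u_k=e^{-k\eps}$. Since $2\cosh\eps=t+t^{-1}-1+t^2$, we have $\eps\to0$ and $-\dot\eps\asymp1/\eps$. We also need
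\begin{equation}
m(u)=\frac{u}{A}\frac{\partial A}{\partial u}=\frac{Y(1-tY)}{t(1-Y^2)},\qquad Y=Y(u),
\end{equation}
where the second form comes from~\eqref{eqn root}. By Lemma~\ref{lem bounds}, $m$ is increasing in $u$ and $m\geq1$.

We have $A(u_k)=1/A(1)\to1/\sqrt2$, and so $Y(u_k)\to1/\sqrt2$. Thus $u_k$ has a limit in $(0,1)$, at which $A$ is analytic in $(t,u)$, and $m(u_k)\to1+\sqrt2$. In particular $k\asymp1/\eps$ and
\begin{equation}\label{eqn gamma}
\frac{2}{(1-t)\,m(u_k)}\longrightarrow\sqrt2 .
\end{equation}

At a node with $\alpha>1$, the stay and switch labels have absolute values
\begin{equation}\label{eqn labels}
1+\frac{1-B(w)}{\alpha-1}\qquad\text{and}\qquad\frac{A(w)(1-B(w))}{\alpha-1}.
\end{equation}
The $j$th ancestor of $v_k$ has $\alpha=A(u_ke^{j\eps})/A(u_k)$, and $1-B(1)\sim2\eps/(1-t)$. Since $\sqrt2>\frac75$, it follows from~\eqref{eqn gamma} that there is a $\delta>0$ such that this ancestor contributes a factor of at least $1+\frac{7}{5j}$ whenever $j\leq\delta/\eps$. The other factors are at least $1$, so $|\Pi(v_k)|\geq c\eps^{-7/5}$. Also $\dot\alpha(v_k)\leq C(1+k|\dot\eps|)\leq C\eps^{-2}$. Hence
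\begin{equation}\label{eqn dominant}
\frac{|\Pi(v_k)|\,(1-B(1))}{\dot\alpha(v_k)}\geq c\,\eps^{8/5}.
\end{equation}

\subsection{The remaining nodes}
Let $v=(u,w)$ be any other critical node. The path from the root to $v$ has $s\geq1$ switch edges, which cut it into blocks of $n_0,\dots,n_s$ nodes. Within block $i$ the second coordinate is constant, say $e^{-y_i}$. Put $\psi(y)=-\log Y(e^{-y})$ and $\psi_i=\psi(y_i)$. Then
\begin{equation}\label{eqn y}
y_{-1}=y_0=0,\qquad y_{i+1}=y_{i-1}+n_i\psi_i\quad(0\leq i\leq s),
\end{equation}
and the last node of block $i$ has
\begin{equation}\label{eqn alphai}
\alpha_i=A(e^{-y_i})A(e^{-y_{i+1}})=\left(t^{-1}e^{-\psi_i}-1\right)\left(t^{-1}e^{-\psi_{i+1}}-1\right).
\end{equation}
Since $\alpha_s=1$, equation~\eqref{eqn alpha} gives
\begin{equation}\label{eqn budget}
\sum_{i=0}^sn_i\psi_i=y_s+y_{s+1}\leq\log2 .
\end{equation}
By~\eqref{eqn root}, $2\cosh\psi(y)=2\cosh\eps+(1-t^2)(1-e^{-y})$. So for $0\leq y\leq\log2$,
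\begin{equation}\label{eqn psi}
\psi(y)\asymp\sqrt{\eps^2+y},\qquad\frac{\partial\psi}{\partial y}\asymp\frac1{\psi(y)},\qquad1-B(e^{-y})\leq\frac{2\psi(y)}{1-t}.
\end{equation}
We need four estimates.

\begin{enumerate}
\item \emph{The number of blocks.} We have $y_{i+1}\geq\psi_i\geq\eps$, and so $\psi_{i+1}\geq c\sqrt{\psi_i}$. By induction $\psi_i\geq c\,\eps^{2^{-i}}$. Thus $\psi_i\geq c$ once $i\geq\log_2\log(1/\eps)$, and~\eqref{eqn budget} gives $s\leq\log_2\log(1/\eps)+C$. Note also that $\psi_s\geq c\sqrt\eps$.

\item \emph{The blocks before the last.} Let $i<s$. The switch child of the last node of block $i$ has $\alpha\geq1$, and $A(w)/w$ is increasing, so $\alpha_i\geq e^{\psi_{i+1}}$. If $\psi_{i+1}$ is small then so is $\psi_i\leq C\psi_{i+1}^2$, and~\eqref{eqn alphai} shows that $\alpha_i$ is close to $2$. In either case $\alpha_i\geq1+c$, and the same then holds throughout the block. By~\eqref{eqn labels} its stay labels are at most $1+C\psi_i$ in absolute value, and its switch label is at most $C\psi_i$. By~\eqref{eqn budget}, these blocks contribute at most $C^s\psi_0\cdots\psi_{s-1}$ to $|\Pi(v)|$.

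\item \emph{The last block.} At $v$ we have $A(u')=1/A(w)\geq1/A(1)$, so $u'\geq u_k$. The $j$th ancestor of $v$ within its block therefore has
\[
\alpha=A(u'e^{j\psi_s})/A(u')\geq1+m(u_k)\,j\psi_s .
\]
By~\eqref{eqn gamma} and~\eqref{eqn psi} it contributes a factor of at most $1+\frac3{2j}$. As $n_s\leq1/\psi_s$, the block contributes at most $C\psi_s^{-3/2}$ to $|\Pi(v)|$.

\item \emph{The derivative.} Regard $y_i$ and $\psi_i$ as functions of $t$, with the $n_i$ fixed. We claim that for some $c\in(0,1)$ and all $0\leq i\leq s$,
\[
-\dot\psi_i\geq c^{i+1}\eps^{-2}\psi_i,\qquad-\dot y_{i+1}\geq c^{i+1}\eps^{-2}y_{i+1}.
\]
The first inequality holds for $\psi_0=\eps$. If it holds up to $i$, then~\eqref{eqn y} gives the second. For $y\geq\eps$ we have $y\,\partial\psi/\partial y\geq c\psi$ by~\eqref{eqn psi}, and $\psi$ decreases with $t$ at fixed $y$. So the second inequality gives the first for $i+1$, and the claim follows.

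Now $\alpha_s=1$ and~\eqref{eqn alphai} force $\max(\psi_s,\psi_{s+1})\geq c$, and hence $y_s+y_{s+1}\geq c$. Since $m\geq1$ and $A$ increases with $t$, we obtain $\dot\alpha(v)\geq-\dot y_s-\dot y_{s+1}\geq c^s\eps^{-2}$.
\end{enumerate}

Combining these estimates gives
\begin{equation}\label{eqn other}
\frac{|\Pi(v)|\,(1-B(w))}{\dot\alpha(v)}\leq C^s\,\psi_0\cdots\psi_{s-1}\,\psi_s^{-1/2}\,\eps^2\leq C^s\,\psi_0\cdots\psi_{s-1}\,\eps^{7/4}.
\end{equation}
It remains to sum over $v$. Given $n_0,\dots,n_{s-1}$, at most one value of $n_s$ gives a critical node. Given $n_0,\dots,n_{i-1}$, the number $\psi_i$ is determined, and~\eqref{eqn budget} leaves at most $1/\psi_i$ choices for $n_i$. So for each $s$ the products $\psi_0\cdots\psi_{s-1}$ sum to at most $1$. By the first estimate, the sum of~\eqref{eqn other} over all critical $v\neq v_k$ is at most $\eps^{7/4}(\log(1/\eps))^C$.

This is negligible compared with~\eqref{eqn dominant}, so the residue~\eqref{eqn residue} is non-zero at $t_k$ for all large $k$. The same is then true of $F(1,1)=E(1,1)/(1-A(1))$ and, by~\eqref{eqn G}, of $G$. This proves Theorem~\ref{thm walks}.

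\section{Prudent polygons}\label{sec polygons}

\subsection{Decomposition and constants}
The last step of a prudent polygon cannot point at the origin. By symmetry, exactly $p_n/8$ polygons of perimeter $2n$ end with a south step from $(1,1)$ to $(1,0)$, and we consider only these.

The final step is not inflating, so it belongs to a run that follows an inflating step from $(0,h)$ to $(1,h)$, with $h\geq1$. This is the first inflating step to the east. Our polygons thus correspond to sequences of complete north, west and south phases, in which the last phase is a north phase finishing at its east end, and all other north and south phases finish at their west ends. Each such sequence extends uniquely to a polygon. Since $R_0=X_0$, we may say that the last phase crosses and that all other vertical phases return.

The height $h$ is the number of inflating north steps. So, up to a factor $t^2$, we obtain the weight $t^{\text{perimeter}}$ by giving each inflating north step an extra weight $t$.

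Define
\begin{equation}
w_0=t,\qquad w_1=Y(w_0),\qquad w_2=Y(w_1).
\end{equation}
Both $w_1$ and $w_2$ are odd power series $t+t^3+\cdots$ with non-negative coefficients. At $t=0.48$ we find $\omega\approx0.732$, $w_1\approx0.646$ and $w_2\approx0.774$. Since $\omega$ is decreasing, for all $0<t\leq0.48$ we have
\begin{equation}\label{eqn range}
w_0,w_1<\omega\qquad\text{and}\qquad A(w_0)A(w_1)<\tfrac14,
\end{equation}
and there is a unique $\tau\in(0,0.48)$ with
\begin{equation}
w_2(\tau)=\omega(\tau).
\end{equation}
At $t=\tau$, equation~\eqref{eqn root} gives both $w_1=2(1-t-t^2-t^3)/(1-t^2)^2$ and $w_1+w_1^{-1}=t^{-1}+t^3$. Eliminating $w_1$ gives the polynomial~\eqref{eqn poly}.

Still at $t=\tau$, let
\[
u_*=\frac{1-\tau-\tau^2}{(1-\tau)(1-\tau^2)}.
\]
Then $Y(u_*)=\tau/(1-\tau)$ lies between $w_2$ and $1$. Hence $w_1<u_*<\omega$ and $A(u_*)A(\omega)=1$. The remaining constants are
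\begin{equation}\label{eqn constants}
\ell=\log\frac{u_*}{w_1(\tau)},\qquad
\sigma=\frac{\pi^2}{\tau(1-\tau^2)\left(w_2'(\tau)-\omega'(\tau)\right)},\qquad
\kappa=3\left(\frac{\sigma\ell^2}{2}\right)^{1/3},
\end{equation}
with $\ell\approx0.145$ and $\sigma\approx2.822$.

The polygons that realise~\eqref{eqn main} travel a long way south inside a strip of width $W$, then return to the north and finally to the east. Creating the strip costs a factor $e^{-\ell W}$, and staying inside it costs $e^{-2\sigma n/W^2}$. The best compromise is
\begin{equation}\label{eqn min}
\min_{W>0}\left(\ell W+\frac{2\sigma n}{W^2}\right)=\kappa n^{1/3},\qquad\text{attained at }W=(4\sigma n/\ell)^{1/3}.
\end{equation}
The same competition is known for random walks penalised by their range \cite{dv} and for compressed walks \cite{compressed}. We now turn this picture into matching bounds.

\subsection{The strip}
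We need the first zero of the denominator $1-B^2Y^{2L}$ in~\eqref{eqn RXS}. For $0<t\leq\frac12$ and $0\leq\theta\leq\pi$, let $\chi=\arg(e^{\ii\theta}-t)$. It increases with $\theta$ and satisfies $\theta\leq\chi\leq2\theta$. Hence $L\theta+2\chi=\pi$ has a unique solution $\theta_L$, which lies in $[\frac\pi{L+4},\frac\pi{L+2}]$.

For $\theta=\theta_L$, the vector $f_i=\sin(i\theta+\chi)$ is positive on $0\leq i\leq L$ and satisfies $f_{-1}=tf_0$ and $f_{L+1}=tf_L$. By~\eqref{eqn inverse} it is the Perron eigenvector of $M_L$, with eigenvalue $1/(t\omega_L)$, where
\begin{equation}\label{eqn omegaL}
\omega_L(t)=\omega+\frac{2(1-\cos\theta_L)}{1-t^2}=\omega+\frac{\pi^2}{(1-t^2)L^2}+O(L^{-3})
\end{equation}
uniformly in $t$. Thus $R_L(w)$ converges for $w<\omega_L$, and $\omega_L$ decreases strictly with $L$. Equation~\eqref{eqn inverse} also shows that $M_L$ is positive definite. Since $f_0^2/\|f\|^2\geq c(L+1)^{-3}$, the spectral theorem gives
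\begin{equation}\label{eqn spectral}
c\,(L+1)^{-3}\,\omega_L^{-H}\leq[w^H]R_L(w)\leq\omega_L^{-H}\qquad(H\geq1).
\end{equation}

\subsection{The upper bound}
Define the \emph{strip width} of a polygon to be the span of its last south phase, or $0$ if it has none. For $W$ at least some large constant $W_0$, equation~\eqref{eqn omegaL} and the intermediate value theorem give $\tau_W\in(\tau,0.48)$ with $w_2(\tau_W)=\omega_{W+1}(\tau_W)$, and
\begin{equation}\label{eqn tauW}
\log(\tau_W/\tau)=\sigma W^{-2}+O(W^{-3}).
\end{equation}

\begin{lem}\label{lem upper}
Let $W\geq W_0$ and $0\leq V\leq W$. At $t=\tau_W$, the polygons of strip width $V$ have total weight at most $W^Ce^{-\ell V}$.
\end{lem}
\begin{proof}
Cut the polygon after its last south phase into a head and a tail. Let $H$ be the height of the box of the head.

The tail consists of a crossing west phase of span $H$, some pairs of returning north and west phases, and a crossing north phase. If this last phase has span $L$, its weight is at most $A(w_0)w_1^L$ by~\eqref{eqn Rbounds}. We split $w_1^L$ into $w_1^V$ and a weight $w_1$ for each inflating west step of the tail. Each pair of returning phases then has weight at most $A(w_0)A(w_1)<\frac14$, and the first phase has weight $X_H(w_1)\leq A(w_1)w_2^H$. So the tails have total weight at most $Cw_1^Vw_2^H$. The same argument bounds the weight of all polygons without a south phase by a constant.

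We absorb $w_2^H$ into the head as a weight $w_2$ for each vertical inflating step. A vertical phase of the head has span $L\leq W$ and weight at most $R_L(w_2)$. At $w=w_2$ the roots of the kernel are $e^{\pm\ii\theta}$ with $\theta=\theta_{W+1}$. Writing $A_0=|e^{\ii\theta}-t|/t$, the calculation of Lemma~\ref{lem phase} gives
\[
R_L(w_2)=A_0\,\frac{\sin(L\theta+\chi)}{\sin(L\theta+2\chi)}\leq A_0(1+\eta_L),\qquad\eta_L=\frac{\pi}{\min(L+2,\,W+1-L)}.
\]
Here we used $\chi\leq2\theta$ and $\sin(L\theta+2\chi)\geq\frac{2\theta}\pi\min(L+2,W+1-L)$. Different vertical phases have different spans, so the factors $1+\eta_L$ contribute at most $\prod_{L\leq W}(1+\eta_L)\leq W^C$ to any head.

Choose $u<\omega$ with $A(u)=1/A_0$. By~\eqref{eqn root} and~\eqref{eqn tauW}, $u=u_*+O(W^{-2})$. Give each inflating west step of the head a weight $u$, and compensate by a factor $u^{-V}$. The $j$th west phase has span at least $j-1$. By~\eqref{eqn Sbounds} its weight is at most $A(u)$, apart from correction factors whose product is at most $e^4$. West and vertical phases alternate, $A_0A(u)=1$, and the head has at most $2V+1$ phases. The heads therefore have total weight at most $W^Cu^{-V}$. Finally $(w_1/u)^V\leq Ce^{-\ell V}$.
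\end{proof}

By~\eqref{eqn tauW}, $\log(\tau_W/\tau)\geq\sigma/(W+C)^2$ for $W\geq W_0$, after increasing $W_0$ if necessary. Apply Lemma~\ref{lem upper} with $W=\max(V,W_0)$, and then~\eqref{eqn min}:
\begin{equation}
p_n\leq C\sum_{W=W_0}^nW^Ce^{-\ell W}\tau_W^{-2n}\leq n^C\tau^{-2n}e^{-\kappa n^{1/3}}.
\end{equation}

\subsection{The lower bound}
Let $n$ be large and $W=\lfloor(4\sigma n/\ell)^{1/3}\rfloor$. We build polygons from three pieces. In this subsection $\omega,\omega_W,w_1,w_2$ and their derivatives are evaluated at $\tau$ unless an argument is shown.

\subsubsection{Creating the strip}
Let $J=\lceil C\log W\rceil$ with $C$ large. A \emph{round} is a returning west phase with at most $J$ inflating steps, followed by a returning south phase. Starting from the origin, perform rounds until the width of the box is at least $W-J$. The width is then less than $W$, and we finish with a straight west phase that makes it exactly $W$. There are at most $W$ rounds.

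Give each step weight $t$, each inflating west step a further weight $u_*$, and each inflating south step a further weight $w_2(t)$. At $t=\tau$ a round has total weight at most $A(u_*)A(\omega)=1$, so these pieces have total weight at most $1$.

Now take $t=\tau-W^{-2}$. By~\eqref{eqn root}, $A(u_*)A(w_2(t))=1-O(1/W)$. Since $u_*<\omega$, the west phases with more than $J$ inflating steps have weight at most $1/W$. Both phases of the $j$th round have span at least $j-1$. So by~\eqref{eqn Rbounds} this round has weight at least $\max(c,1-C/j)$, whatever precedes it. The final straight phase has weight at least $(tu_*)^J$. The total weight of the pieces is therefore at least $W^{-C}$.

Pieces longer than $W^{5/2}$ contribute at most $(t/\tau)^{W^{5/2}}\leq e^{-\sqrt W}$ to this total. By the pigeonhole principle there are $H_0\leq N_0\leq W^{5/2}$ such that the number $Z$ of pieces of height $H_0$ and length $N_0$ satisfies
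\begin{equation}\label{eqn piece1}
Z\,\tau^{N_0}\geq n^{-C}u_*^{-W}\omega^{-H_0}.
\end{equation}

\subsubsection{Travelling south}
Let $m_1=-\tau\omega'/\omega$ and $m_2=\tau w_2'/\omega$, both of which are positive. Choose an integer $H_1$ such that $H=H_0+H_1$ satisfies
\begin{equation}\label{eqn H}
N_0+m_1H_1+m_2H=2n+O(1).
\end{equation}
Since $N_0=O(n^{5/6})$, we have $H_1\asymp n$. The second piece is a returning south phase of span $W$ with $H_1$ inflating steps. Its length generating function is $U(t)=[w^{H_1}]R_W(w)$. By~\eqref{eqn omegaL} and~\eqref{eqn spectral},
\[
\log\frac{U(\tau e^s)}{U(\tau)}=m_1H_1s+O(\log n)\qquad\text{for }s=\pm\sqrt{(\log n)/n}.
\]
By Chernoff's bound, at least half of $U(\tau)$ comes from lengths $N_1$ with $|N_1-m_1H_1|\leq C\sqrt{n\log n}$. Summing over these lengths,
\begin{equation}\label{eqn piece2}
\sum_{N_1}\tau^{N_1}[t^{N_1}]U(t)\geq n^{-C}\omega_W^{-H_1}.
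\end{equation}

\subsubsection{Returning to the origin}
The third piece is a crossing west phase followed by a crossing north phase. With the extra weight on inflating north steps, it is counted by
\[
T(t)=\sum_{j\geq1}X_{W+j}(t)\,[u^j]X_H(u).
\]
For the perimeter to be $2n$ we need the coefficient of $t^{N_2}$, where $N_2=2n-2-N_0-N_1$. By~\eqref{eqn H}, $N_2=m_2H+O(\sqrt{n\log n})$. The first two pieces end at $(-W,-H)$, so $N_2\equiv W+H\pmod2$. We claim that
\begin{equation}\label{eqn piece3}
\tau^{N_2}[t^{N_2}]T(t)\geq n^{-C}w_1^W\omega^H .
\end{equation}

Expanding the denominator of $X_{W+j}$ in~\eqref{eqn RXS} gives
\[
T(t)=A(t)(1-B(t))\sum_{i\geq0}B(t)^{2i}\,w_1(t)^{(2i+1)W}X_H\!\left(w_1(t)^{2i+1}\right).
\]
On a circle $|t|=r$, with $r$ near $\tau$, the series $A,B,Y$ are bounded by their values at the corresponding positive arguments. At $t=r$ we have $Y(w_1(r)^3)<w_2(r)<1$. Hence, uniformly on such circles,
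\begin{equation}\label{eqn T}
T(t)=\beta(t)\,w_1(t)^Ww_2(t)^H+O\!\left(e^{-cH}w_1(r)^Ww_2(r)^H\right).
\end{equation}
Here $\beta(t)$ is the product of the values of $A(1-B)$ at $w=t$ and $w=w_1(t)$. It is an even analytic function with $\beta(\tau)>0$.

We now use the saddle point method for large powers \cite[Section VIII.8]{fs}. Let
\[
f(s)=W\log w_1(\tau e^s)+H\log w_2(\tau e^s)-N_2s .
\]
Then $f''\asymp n$ near $0$, and $f'(0)=O(\sqrt{n\log n})$. So $f$ has a critical point $s_0=O(\sqrt{(\log n)/n})$, and $f(s_0)=f(0)-O(\log n)$. Apply Cauchy's formula on the circle of radius $r=\tau e^{s_0}$. By parity, the left and right half circles contribute equally to the main term of~\eqref{eqn T}. For $|\theta|\leq\pi/2$ we have $|w_2(re^{\ii\theta})|\leq w_2(r)e^{-c\theta^2}$ and $|w_1(re^{\ii\theta})|\leq w_1(r)$. Rescaling $\theta$ by $\sqrt n$ and using dominated convergence gives
\[
\tau^{N_2}[t^{N_2}]T(t)\sim\frac{2\beta(\tau)\,e^{f(s_0)}}{\sqrt{2\pi f''(s_0)}}
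\]
uniformly in $N_2$. Since $w_2=\omega$, this proves~\eqref{eqn piece3}.

\subsubsection{Combining the pieces}
The second and third pieces are the last three phases of the sequence, so different choices give different polygons. Multiplying~\eqref{eqn piece1}, \eqref{eqn piece2} and~\eqref{eqn piece3}, we get
\[
p_n\tau^{2n}\geq n^{-C}e^{-\ell W}(\omega/\omega_W)^{H_1}.
\]
By~\eqref{eqn H}, $H_1\leq2n/(m_1+m_2)+O(1)$. Equations~\eqref{eqn constants} and~\eqref{eqn omegaL} then give $H_1\log(\omega_W/\omega)\leq2\sigma n/W^2+O(1)$. By~\eqref{eqn min}, $p_n\geq n^{-C}\tau^{-2n}e^{-\kappa n^{1/3}}$, which completes the proof of~\eqref{eqn main}.

\subsection{The generating function is not D-finite}
We use the theorem of Andr\'e, Chudnovsky and Katz \cite[Section 3]{andre}, in the way that is now standard for counting sequences (see \cite{brs,gp}). It states that if a D-finite series has integer coefficients and positive radius of convergence, then its differential equation of minimal order has only regular singular points, with rational exponents.

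Suppose that $P$ is D-finite, and let $z_0=1/\mu$. Just to the left of $z_0$, the function $P$ then has a convergent expansion in terms $(z_0-z)^\rho\log^j(z_0-z)$. Here $j$ is bounded, and the exponents $\rho$ are bounded below and have a common denominator. By~\eqref{eqn main}, $p_nz_0^n$ decays faster than any power of $n$, so every derivative of $P$ is bounded on $[0,z_0)$. If a term with $j>0$ or $\rho\notin\{0,1,2,\dots\}$ were present, the leading such term would make some derivative unbounded. Hence $P$ is analytic at $z_0$. But $z_0$ is its radius of convergence, which contradicts Pringsheim's theorem. This proves Theorem~\ref{thm polygons}.

\section{Discussion}\label{sec discussion}
The two theorems come from different denominators. For walks it is $1-A(u)A(w)$, created by eliminating the extra unknown. For polygons it is $1-B^2Y^{2L}$, created by the two interacting boundaries of a phase.

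The constant $\ell$ is small, so the stretched exponential in~\eqref{eqn main} varies slowly over the range accessible to series analysis. This may explain why a power law fit gives a growth constant slightly below $\mu$. We also note that forgetting the root and orientation of a polygon changes $p_n$ by a factor of at most $4n$. Theorem~\ref{thm polygons} therefore holds for unrooted polygons too.

We have not determined the $O(\log n)$ term. Equation~\eqref{eqn spectral} suggests that strip width $W$ has amplitude of order $W^{-3}$, and about $n^{1/6}$ widths lie near the minimum in~\eqref{eqn min}. This heuristic leads to the following.

\begin{conj}
There is a constant $K>0$ such that $p_n\sim K\mu^ne^{-\kappa n^{1/3}}n^{-5/6}$.
\end{conj}

Neither accumulating poles nor a stretched exponential rules out a non-linear differential equation.

\begin{quest}
Is either of $G(t)$ and $P(z)$ D-algebraic?
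\end{quest}

\end{document}
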